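# The sharp dependence threshold for Komlós–Major–Tusnády approximation of non-stationary time series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a causal, possibly non-stationary time series with $p>2$ moments whose cumulative functional dependence measure decays like $i^{-A}$. For large $p$, the known Gaussian approximations with the optimal error $n^{1/p}$ require $A$ to grow linearly in $p$. We prove that $A>1/2-1/p$ suffices and that this threshold is sharp. The approximation matches the covariance of the series exactly, holds in $L^p$, has no logarithmic loss, and needs no non-degeneracy assumption. We also find the exact threshold for approximation by $B(\mathbb ES_j^2)$ and prove almost sure versions. The threshold $1/2-1/p$ is new even for stationary series.

## 1. Introduction

### Setting

Let $(\varepsilon_s)_{s\in\mathbb Z}$ be i.i.d. and $\mathcal F_t=\sigma(\varepsilon_s:s\le t)$. Let
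$$X_t=g_t(\dots,\varepsilon_{t-1},\varepsilon_t),\qquad t\ge1,$$
be real and centered, and put $S_j=X_1+\dots+X_j$. A finite series is extended by zeros. The series is *stationary* if $g_t$ does not depend on $t$.

Let $X_{t,\{s\}}$ be $X_t$ with $\varepsilon_s$ replaced by an independent copy. Following Wu [W05], set
$$\delta_p(k)=\sup_t\|X_t-X_{t,\{t-k\}}\|_p,\qquad \Theta_{i,p}=\sum_{k\ge i}\delta_p(k),\qquad \mu_{p,A}=\sup_{i\ge0}(i+1)^A\Theta_{i,p}.$$
With $P_s=\mathbb E(\cdot|\mathcal F_s)-\mathbb E(\cdot|\mathcal F_{s-1})$ and $d_s=\sum_{t\ge s}P_sX_t$, define two clocks:
$$w_j=\mathbb ES_j^2,\qquad v_j=\sum_{s=1}^j\mathbb Ed_s^2 .$$
In the stationary case $v_j=\sigma^2j$, where $\sigma^2\geq0$ is the long-run variance. Throughout, $B$ is a standard Brownian motion. Two further conditions appear below.

- **(UI)** For each $a>0$, $\sup_t\mathbb E|X_t|^p1\{|X_t|^p\ge an\}\to0$ as $n\to\infty$.
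- **(ND)** There are $c>0$ and $l_0$ such that $\mathbb E(S_j-S_i)^2\ge c(j-i)$ whenever $0\le i<j\le n$ and $j-i\ge l_0$.

### Previously known results

For i.i.d. variables with $p$ moments the optimal error is $o(n^{1/p})$ [KMT]. Put
$$A_0=\max\Big\{1,\tfrac{p^2-p-2+(p-2)\sqrt{p^2+10p+1}}{4p}\Big\},\qquad A_0'=\max\Big\{1,\tfrac{p^2-4+(p-2)\sqrt{p^2+20p+4}}{8p}\Big\}.$$

- For stationary series, Berkes, Liu and Wu [BLW] obtained the error $o(n^{1/p})$ almost surely for $A>A_0'$, with a logarithmic refinement at $A_0'$. Liu and Lin [LL] treat $p<4$ with the exponent $(p-2)/(8-2p)$. Cuny, Dedecker and Merlevède [CDM] give variants of [BLW] using other coupling coefficients.
- Karmakar and Wu [KW] obtained the error $o_P(n^{1/p})$ for non-degenerate, non-stationary vector series when $A>A_0'$.
- Bonnerjee, Karmakar and Wu [BKW, Theorems 2.2–2.5] approximate $S_j$, under (UI), by $B(w_j)$ and by a Gaussian process with the covariance of $S$. For $A>A_0$ their error is $o_P(n^{1/p}\sqrt{\log n})$, and covariance matching also requires the block variances to diverge. They remove the logarithm under (ND) and $A>A_0'$, or by using the covariance of a truncated series instead.
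- Ge and Liu [GL] recently proved $S_n-B(w_n)=o(n^{1/p}\sqrt{\log n})$ almost surely for non-stationary series stochastically dominated by an $L^p$ variable. For $p\le3$ they assume $A>1$.

### New results

**Theorem 1.** *Let $p>2$, $A>\frac12-\frac1p$ and $\mu_{p,A}\le\mu<\infty$. Let $(T_j)_{j\le n}$ be any one of the following:*

*(a) a centered Gaussian vector with the covariance of $(S_j)_{j\le n}$;*

*(b) $T_j=B(v_j)$;*

*(c) $T_j=B(w_j)$, provided that $A>1-\frac2p$ or that (ND) holds.*

*Then there is a coupling with*
$$\Big\|\max_{j\le n}|S_j-T_j|\Big\|_p\le C\mu\,n^{1/p}.$$
*The constant $C$ depends only on $p$ and $A$, and also on $c/\mu^2$ and $l_0$ if (ND) is used. Under (UI) the couplings can be chosen so that the left side is $o(n^{1/p})$. The series may depend on $n$, as long as $\mu,c,l_0$ do not.*

**Theorem 2.** *Let $p>2$, $A>\frac12-\frac1p$ and $\mu_{p,A}<\infty$. On an extension of the probability space there is a Brownian motion such that, for every $\epsilon>0$,*
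$$S_n-B(v_n)=o\big(n^{1/p}(\log n)^{1/p+\epsilon}\big)\quad\text{a.s.}$$
*If $A>1-\frac2p$, the same holds with $w_n$ in place of $v_n$. If the series is stationary, $B$ can be chosen so that*
$$S_n-\sigma B(n)=o(n^{1/p})\quad\text{a.s.}$$

**Theorem 3 (sharpness).** *Let $p>2$. In each case below there is a series with (UI) and $\mu_{p,A}<\infty$ for which no couplings give $\max_{j\le n}|S_j-T_j|=o_P(n^{1/p})$.*

*(i) $A=\frac12-\frac1p$, and the $(T_j)_{j\le n}$ are arbitrary centered Gaussian vectors.*

*(ii) $A=1-\frac2p$, and $T_j=B(w_j)$.*

*(iii) $0<A<\frac12-\frac1p$, the series is stationary and satisfies (ND), and the $(T_j)_{j\le n}$ are arbitrary centered Gaussian vectors.*

Under (UI), the comparison with [BKW] is as follows. Here $A_0\sim p/2$ and $A_0'\sim p/4$ as $p\to\infty$.

| Approximation | [BKW] | Theorem 1, error $o(n^{1/p})$ in $L^p$ |
|---|---|---|
| Matching covariance | $A>A_0$, diverging block variances, $o_P(n^{1/p}\sqrt{\log n})$ | $A>\frac12-\frac1p$ |
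| $B(w_j)$ | $A>A_0$, $o_P(n^{1/p}\sqrt{\log n})$ | $A>1-\frac2p$ |
| Either, under (ND) | $A>A_0'$, $o_P(n^{1/p})$ | $A>\frac12-\frac1p$ |

For $0<A\le\frac12-\frac1p$, Theorem 1 with a smaller value of $p$ gives the error $O_P(n^{1/2-A+\epsilon})$ in (a) and (b). The example for Theorem 3(i) shows that this is optimal up to $\epsilon$. We do not treat vector-valued series, and we do not decide the endpoint $A=\frac12-\frac1p$ under (ND).

### Method

The proofs in [BLW, KW, BKW] use one block length. We use an induction over block lengths. Its main step (Proposition 7) says that if each of $K$ independent blocks is within $\eta$ of a Gaussian walk with the same total variance, then their concatenation is within about $\eta K^{3/r}$ of a Gaussian walk in $L^r$. Adding the block errors would only give $\eta\sqrt K$. The induction loses a factor $n^\epsilon$, which we remove by a swapping argument that makes the large jumps independent of everything else.

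Several ingredients come from earlier work. Dyadic constructions go back to [KMT]. Applying Sakhanenko's theorem conditionally is an idea of [BLW]. Bounding a transport distance by the velocity of a Gaussian interpolation, through a Stein-type identity, follows [LNP] and [Bo]. Chatterjee [Ch] gave a different Stein approach to strong embeddings. The exponent $\frac12-\frac1p$ is familiar from martingale approximation [W07] and from Nagaev's inequality [LXW].

## 2. Notation and standard tools

For $x\in\mathbb R^n$ write
$$\Sigma x=x_1+\dots+x_n,\qquad |x|_*=\max_{k\le n}|x_1+\dots+x_k|.$$
For a random vector put $[U]_r=\||U|_*\|_r$. Let $\mathcal W_r(U,V)$ be the infimum of $[U-V]_r$ over all couplings. This is a metric on laws. Optimal couplings exist and can be chosen measurably in a parameter, so bounds for conditional laws can be integrated [V, Theorem 4.8 and Corollary 5.22].

For centered $U$, let $U^G$ be a centered Gaussian vector with the same covariance. A *white* vector is a centered Gaussian vector with independent coordinates. Constants $C$ depend only on the exponents in use, unless stated otherwise. In this section $r\ge2$.

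**Independent blocks.** Let $U_k$ be independent centered vectors supported on disjoint intervals. The inequalities of Doob and Rosenthal give
$$\Big[\sum_kU_k\Big]_r\le C\Big(\sum_k[U_k]_r^r\Big)^{1/r}+C\Big(\sum_k\|\Sigma U_k\|_2^2\Big)^{1/2}.\tag{1}$$
In particular, a white vector satisfies $[\Gamma]_r\le C\|\Sigma\Gamma\|_2$. Two white vectors with coordinate standard deviations $a_i$ and $a_i'$ therefore satisfy
$$\mathcal W_r(\Gamma,\Gamma')\le C\Big(\sum_i(a_i-a_i')^2\Big)^{1/2}.\tag{2}$$

**Truncation.** Suppose also that $\sum_k[U_k]_r^r\le b^r$. Let $\bar U_k$ be $U_k1\{|U_k|_*\le b\}$ minus its mean. Since $\mathbb E|U_k|_*^21\{|U_k|_*>b\}\le b^{2-r}[U_k]_r^r$, inequality (1) gives
$$|\bar U_k|_*\le2b,\qquad\sum_k\|\Sigma(U_k-\bar U_k)\|_2^2\le b^2,\qquad\Big[\sum_k(U_k-\bar U_k)\Big]_r\le Cb.\tag{3}$$

**Gaussian maxima.** The maximum modulus of $n$ centered Gaussian variables has $L^r$ norm at most $C\sqrt{\log2n}$ times their largest standard deviation. Hence, for centered $U,V\in\mathbb R^n$,
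$$[U^G]_r\le C\sqrt{\log 2n}\,[U]_2,\qquad\mathcal W_r(U^G,V^G)\le C\sqrt{\log2n}\;\mathcal W_2(U,V).\tag{4}$$
For the second bound, take the Gaussian version of an optimal pair.

**Sakhanenko's theorem** [S]. If $r>2$ and $Y$ has independent centered coordinates, then
$$\mathcal W_r(Y,Y^G)\le C\Big(\sum_i\mathbb E|Y_i|^r\Big)^{1/r}.\tag{5}$$

**Flows.** Let $Y(t),V(t)$, $0\le t\le1$, be jointly measurable random vectors. Assume that $Y(t)$ is continuous in law, that $\sup_t[V(t)]_r<\infty$, and that
$$\tfrac{d}{dt}\mathbb Ef(Y(t))=\mathbb E\langle V(t),\nabla f(Y(t))\rangle\qquad(f\in C_c^\infty,\ 0<t<1).$$
Then
$$\mathcal W_r(Y(0),Y(1))\le\int_0^1[V(t)]_r\,dt.\tag{6}$$
Indeed, the laws solve the continuity equation with the field $\mathbb E(V(t)\mid Y(t)=y)$. By the superposition principle [AGS, Theorem 8.2.1], they are the marginals of a random integral curve of this field. The inequalities of Minkowski and Jensen then give (6).

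## 3. Independent summands that are nearly Gaussian

In this section and the next, $r>2$. The first lemma converts third derivatives into a velocity with small partial sums.

**Lemma 4.** *Let $U,\kappa$ be random vectors in $\mathbb R^K$ with $\|\kappa_i\|_r\le M$. Let $Z\sim N(0,\theta^2\mathrm{Id})$ be independent of $(U,\kappa)$. There is a random vector $V$ with $[V]_r\le CM\theta^{-2}K^{1/r}$ such that*
$$\sum_i\mathbb E\,\kappa_i\,\partial_i^3f(U+Z)=\mathbb E\langle V,\nabla f(U+Z)\rangle\qquad(f\in C_c^\infty).$$

*Proof.* We may assume that $K$ is a power of two. To do so, add coordinates with $\kappa_i=0$ on which $f$ does not depend, and discard them at the end.

For a dyadic interval $I$, put $a_I=1_I/|I|$ and $\kappa_I=\sum_{i\in I}\kappa_i$. Let $a_I^+$ be the vector $a_{I'}$ of the parent $I'$ of $I$, with $a_I^+=0$ at the root. Telescoping along the ancestors of each $i$ gives
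$$\sum_i\kappa_i\partial_i^3=\sum_I\kappa_I\big(\partial_{a_I}^3-\partial_{a_I^+}^3\big)=\sum_I\kappa_I\big(\partial_{a_I}^2+\partial_{a_I}\partial_{a_I^+}+\partial_{a_I^+}^2\big)\partial_{a_I-a_I^+}.$$
Gaussian integration by parts in $Z$ replaces $\partial_a\partial_b$ by multiplication with
$$\mathcal H(a,b)=\theta^{-4}\langle a,Z\rangle\langle b,Z\rangle-\theta^{-2}\langle a,b\rangle,\qquad\|\mathcal H(a,b)\|_r\le C\theta^{-2}|a||b|.$$
So the identity holds with $V=\sum_Ic_I(a_I-a_I^+)$, where
$$c_I=\kappa_I\big(\mathcal H(a_I,a_I)+\mathcal H(a_I,a_I^+)+\mathcal H(a_I^+,a_I^+)\big).$$
Since $|a_I^+|^2\le|a_I|^2=1/|I|$, independence gives $\|c_I\|_r\le CM\theta^{-2}$.

The partial sums of $a_I-a_I^+$ are bounded by $1$. Unless $I$ is the root, they vanish outside the parent of $I$. Therefore
$$[V]_r\le2\sum_j\Big\|\max_{|I|=2^j}|c_I|\Big\|_r\le CM\theta^{-2}\sum_j(K2^{-j})^{1/r}\le CM\theta^{-2}K^{1/r}.\qquad\square$$

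**Proposition 5.** *Let $(G_i,\Delta_i)$, $i\le K$, be independent pairs with $G_i\sim N(0,s_i^2)$, $s_i\le s$ and $\mathbb E\Delta_i=0$. Put $Y_i=G_i+\Delta_i$.*

*(i) If $|\Delta_i|\le b$ for all $i$, then $\mathcal W_r(Y,Y^G)\le CbK^{1/r}\log^2(2+s/b)$.*

*(ii) If $\|\Delta_i\|_r\le b$ for all $i$, then $\mathcal W_r(Y,Y^G)\le CbK^{2/r}\log^2(2+s/b)$.*

*Proof.* For (ii), truncate the $\Delta_i$ at level $bK^{1/r}$. By (3) and (2), this moves both $Y$ and $Y^G$ by at most $CbK^{1/r}$. Then apply (i).

For (i), scale so that $b=1$. Disjoint classes of indices can be coupled independently, and their errors add. The class $\{s_i\le8\}$ costs $CK^{1/r}$ by (5). The other indices fall into $O(\log(2+s))$ classes of the form $R<s_i\le2R$, with $8\le R\le s$. It suffices to prove the bound $CK^{1/r}\log R$ for one such class.

*Step 1: creating a Gaussian component.* Enlarge the space, independently for each $i$, so that $G_i=G_i'+G_i''$ with independent centered normal terms of variances $u_i^2=s_i^2-4$ and $4$.

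Given $G_i'$, the variable $Y_i$ has mean $G_i'+m_i$ with $|m_i|\le1$, standard deviation $\lambda_i\in[1,3]$, and centered $r$-th absolute moment at most $C$. Take fresh independent random signs $\epsilon_i$ and standard normals $N_i$, and put
$$W_i=G_i'+m_i+\sqrt{\lambda_i^2-1}\,\epsilon_i.$$
Then $W_i+N_i$ has the same conditional mean and variance as $Y_i$. Applying (5) to both vectors, conditionally on $G'$, gives
$$\mathcal W_r(Y,W+N)\le CK^{1/r}.$$
The $W_i$ are independent and centered, and $|W_i-G_i'|\le4$. Their variances satisfy
$$\omega_i^2:=\mathbb EW_i^2=\mathbb EY_i^2-1\ge s_i^2-2s_i\ge R^2/2.$$

*Step 2: a Stein identity.* Drop the index $i$, and note that $4\le u\le2R$. Let
$$\rho_W(x)=\mathbb E\big[\omega^21\{W>x\}-W(W-x)_+\big].$$
For a Schwartz function $\psi$, Fubini's theorem gives
$$\mathbb E[\omega^2\psi'(W)-W\psi(W)]=\int\rho_W\psi''.$$
Gaussian integration by parts gives $\mathbb E[u^21\{G'>x\}-G'(G'-x)_+]=0$. Subtract this from $\rho_W(x)$. For $x\ge0$, the derivative of $y\mapsto y(y-x)_+$ is bounded by $2|y|1\{y>x\}$. Also $|\omega^2-u^2|\le12u$. Hence
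$$|\rho_W(x)|\le12u\,\mathbb P(G'>x-4)+u^2\,\mathbb P(|G'-x|\le4)+8\,\mathbb E\big[(|G'|+4)1\{G'>x-4\}\big].$$
Since $4/u\le1$, each term is at most $Cu\,e^{|x|/u}\varphi(x/u)$, where $\varphi$ is the standard normal density. The same bound holds for almost every $x<0$, because $\rho_W(x)=-\rho_{-W}(-x)$ away from the atoms of $W$.

Dividing $\rho_W$ by the density of $G'$, we obtain a function $h$ such that
$$\mathbb E[\omega^2\psi'(W)-W\psi(W)]=\mathbb E\,h(G')\psi''(G'),\qquad|h(x)|\le CR^2e^{|x|/u}.\tag{7}$$

*Step 3: the flow.* For $t\in[0,1]$, put
$$\theta^2=\frac{1+tR^2}{2},\qquad \zeta_i^2=1+t\omega_i^2-\theta^2\ge\frac12.$$
With a further independent standard normal vector $N'$, let
$$Y_i(t)=\sqrt{1-t}\,W_i+\zeta_iN_i+\theta N_i'.$$
Then $Y(0)$ has the law of $W+N$, and $Y(1)$ has the law of $Y^G$.

Fix $f\in C_c^\infty$ and $t<1$. Let $\psi_i(x)$ be the expectation of $\partial_if(Y(t))$ when $W_i$ is replaced by $x$. This is a Schwartz function. By (7),
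$$\begin{aligned}\frac d{dt}\mathbb Ef(Y(t))&=\frac1{2\sqrt{1-t}}\sum_i\mathbb E\big[\omega_i^2\psi_i'(W_i)-W_i\psi_i(W_i)\big]\\&=\frac{\sqrt{1-t}}2\sum_i\mathbb E\,h_i(G_i')\,\partial_i^3f\big(Y(t)+\zeta_ic_ie_i\big).\end{aligned}$$
Here $e_i$ is the $i$-th unit vector and $c_i=\sqrt{1-t}\,(G_i'-W_i)/\zeta_i$, so $|c_i|\le6$.

Absorb the shift into $N_i$ by a change of variables. The last expression becomes $\sum_i\mathbb E\,\kappa_i\partial_i^3f(Y(t))$, where
$$\kappa_i=\tfrac12\sqrt{1-t}\;h_i(G_i')\,e^{c_iN_i-c_i^2/2},\qquad\|\kappa_i\|_r\le CR^2.$$
Lemma 4, with $Z=\theta N'$, and (6) now give
$$\mathcal W_r(W+N,Y^G)\le CK^{1/r}\int_0^1\frac{R^2\,dt}{1+tR^2}\le CK^{1/r}\log R.\qquad\square$$

## 4. Independent blocks that are nearly Gaussian

To pass from summands to blocks, we must make the interior of each block independent of its sum. The next lemma is the tool for this.

**Lemma 6.** *Let $\gamma$ be the standard Gaussian measure on $\mathbb R^m$. Let $\nu=e^F\gamma$ be a probability measure with $\sup F-\inf F\le a$. Then there is a coupling $z\sim\nu$, $z'\sim\gamma$ with $|z-z'|\le2a$ almost surely.*

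*Proof.* Write $\operatorname{logit}x=\log\frac x{1-x}$. For a closed set $E$ with $0<\gamma(E)<1$, we have $\operatorname{logit}\nu(E)\le\operatorname{logit}\gamma(E)+a$. The normal distribution function $\Phi$ satisfies
$$(\operatorname{logit}\Phi)'=\frac{\varphi}{\Phi(1-\Phi)}\ge\frac12.$$
By the Gaussian isoperimetric inequality, the closed $2a$-neighbourhood of $E$ has $\gamma$-measure at least $\Phi(\Phi^{-1}(\gamma(E))+2a)\ge\nu(E)$. The same conclusion is trivial if $\gamma(E)\in\{0,1\}$. Strassen's theorem gives the coupling. $\square$

**Proposition 7.** *Let $U_1,\dots,U_K$ be independent centered vectors supported on consecutive disjoint intervals. Let $\Gamma_1,\dots,\Gamma_K$ be independent white vectors supported on the same intervals. Suppose that*
$$\mathcal W_r(U_k,\Gamma_k)\le\eta,\qquad\|\Sigma U_k\|_2=\sigma_k,\qquad\|\Sigma\Gamma_k\|_2=s_k\le s,$$
*where $\eta>0$. Then, with $L=\log^2(2+s/\eta)$,*
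$$\mathcal W_r\Big(\sum_kU_k,\sum_k\Gamma_k\Big)\le C\eta K^{3/r}L+C\Big(\sum_k(\sigma_k-s_k)^2\Big)^{1/2}.$$

*Proof.* Take independent optimal couplings $(U_k,\Gamma_k)$. Put $G_k=\Sigma\Gamma_k$ and $\Delta_k=\Sigma(U_k-\Gamma_k)$.

Let $u_k$ be the probability vector on the $k$-th interval that is proportional to the coordinate variances of $\Gamma_k$. If $s_k=0$, take any probability vector on that interval. The bridge $\beta_k=\Gamma_k-G_ku_k$ has sum zero and is independent of $G_k$. Put $\Psi(\beta,y)=\sum_k(\beta_k+y_ku_k)$. Then $\Psi(\beta,G)=\sum_k\Gamma_k$, and for any bridges of sum zero,
$$|\Psi(\beta,y)-\Psi(\beta',y')|_*\le\max_k|\beta_k-\beta_k'|_*+|y-y'|_*.\tag{8}$$

*Step 1: truncation.* Let $b=2\eta K^{1/r}$. Truncate $\Delta_k$ at level $b/2$ as in (3), so that $|\bar\Delta_k|\le b$, and put $Y_k=G_k+\bar\Delta_k$. The vector $U_k-\Gamma_k-\Delta_ku_k$ has sum zero and $[\,\cdot\,]_r$-norm at most $2\eta$. Together with (3) and (8), this gives
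$$\Big[\sum_kU_k-\Psi(\beta,Y)\Big]_r\le Cb,\qquad\sum_k(\|Y_k\|_2-\sigma_k)^2\le b^2.\tag{9}$$

*Step 2: conditioning on the bridges.* Given $\beta$, the pairs $(G_k,\bar\Delta_k)$ are independent, and still $G_k\sim N(0,s_k^2)$. Let $m_k(\beta_k)$ and $\lambda_k(\beta_k)$ be the conditional mean and standard deviation of $Y_k$. We take versions with $|m_k|\le b$ and $|\lambda_k-s_k|\le b$ everywhere.

With fresh standard normals $N_k$, put $Y_k'=m_k(\beta_k)+\lambda_k(\beta_k)N_k$. Proposition 5(i), applied conditionally on $\beta$, gives
$$\mathcal W_r\big(\Psi(\beta,Y),\Psi(\beta,Y')\big)\le CbK^{1/r}L.$$

*Step 3: decoupling the bridges.* Independently for each $k$, we construct a copy $\beta_k'$ of $\beta_k$ that is independent of $Y_k'$ and satisfies $[\beta_k-\beta_k']_r\le Cb$.

If $s_k\le2b$, an independent copy will do, since $[\beta_k]_r\le Cs_k$.

If $s_k>2b$, write $\beta_k=\Lambda z$, where $z$ is standard normal and independent of $N_k$, and $\Lambda$ is linear with $|\Lambda x|_*\le2s_k|x|$. Given $Y_k'=y$, the density of $z$ with respect to $\gamma$ is proportional to
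$$\exp\Big(-\log\lambda-\frac{(y-m)^2}{2\lambda^2}\Big),\qquad m=m_k(\Lambda z),\quad\lambda=\lambda_k(\Lambda z).$$
On the rectangle $|m|\le b$, $|\lambda-s_k|\le b$, the gradient of the exponent in $(m,\lambda)$ is at most $Cs_k^{-1}(1+y^2/s_k^2)$. So its oscillation is at most $Cbs_k^{-1}(1+y^2/s_k^2)$.

Lemma 6 gives $z'$ with conditional law $\gamma$ for every $y$, such that $\beta_k'=\Lambda z'$ satisfies
$$|\beta_k-\beta_k'|_*\le Cb\big(1+(Y_k'/s_k)^2\big)\le Cb(1+N_k^2).$$
This completes the construction. By (8), replacing $\beta$ by $\beta'$ costs at most $CbK^{1/r}$.

*Step 4: the block sums.* Now $\beta'$ is independent of $Y'$. The variables $Y_k'-s_kN_k$ are centered and have $L^r$ norm at most $Cb$. Proposition 5(ii) gives $\mathcal W_r(Y',(Y')^G)\le CbK^{2/r}L$. Since $\|Y_k'\|_2=\|Y_k\|_2$, (2) and (9) give
$$\mathcal W_r((Y')^G,G)\le Cb+C\Big(\sum_k(\sigma_k-s_k)^2\Big)^{1/2}.$$
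Realize these two couplings independently of $\beta'$ and use (8). Adding the errors of the four steps proves the claim. $\square$

## 5. Tree families

In this section $n$ is a power of two, and $I$ ranges over the dyadic subintervals of $\{1,\dots,n\}$.

A *tree family* is a family $(D_I)$ of centered random vectors, with $D_I$ supported on $I$, such that the subfamilies $(D_{I'})_{I'\subseteq I}$ attached to pairwise disjoint intervals $I$ are mutually independent. Write
$$H^I=\sum_{I'\subseteq I}D_{I'},\qquad\sigma_I=\|\Sigma H^I\|_2,\qquad H=\sum_ID_I.$$

**Proposition 8.** *Let $r>2$. Suppose two tree families satisfy $[D_I]_r\le b$, $[\tilde D_I]_r\le b$ and $|\sigma_I-\tilde\sigma_I|\le b$ for all $I$. Then*
$$\mathcal W_r(H,\tilde H)\le Cb\,n^{5/r}.$$

*Proof.* Take $b=1$ and $n\ge2$. Let $K=2^{\lceil(\log_2n)/r\rceil}\le2n^{1/r}$. Factor $n=K_1\cdots K_h$ into powers of two with $2\le K_i\le K$ and $h\le\lceil r\rceil$. Say that intervals of length $K_1\cdots K_i$ have rank $i$. Singletons have rank $0$.

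For each such interval we define a white vector $\Gamma^I$ on $I$ with $\|\Sigma\Gamma^I\|_2=\sigma_I$. For a singleton this condition determines it. An interval $I$ of rank $i\geq1$ splits into $K_i$ intervals $I_k$ of rank $i-1$. Let $\Gamma^I$ be the independent sum $\sum_k\Gamma^{I_k}$, rescaled to have the required variance. If that sum is zero, take any white vector on $I$ with the required variance.

The difference $H^I-\sum_kH^{I_k}$ is a sum of fewer than $K$ of the vectors $D_{I'}$, and likewise for $\tilde H$. Therefore $|\sigma_I-(\sum_k\sigma_{I_k}^2)^{1/2}|\le K$, and
$$\mathcal W_r\Big(\Gamma^I,\sum_k\Gamma^{I_k}\Big)\le CK,\qquad\Big[\tilde H^I-\sum_k\tilde H^{I_k}\Big]_r\le K.$$

Let $\eta_i$ be the maximum of $K$ and of the distances $\mathcal W_r(\tilde H^I,\Gamma^I)$ over intervals of rank $i$. Then $\eta_0\le CK$. Since $\sigma_I\le2n$, Proposition 7 gives
$$\eta_i\le C\eta_{i-1}K_i^{3/r}\log^2(4n)+CK\le C\eta_{i-1}K_i^{3/r}\log^2(4n).$$
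Hence $\eta_h\le CKn^{3/r}\log^{2h}(4n)\le Cn^{5/r}$. The same argument applies to $H$, with the same white vectors. The triangle inequality finishes the proof. $\square$

The jointly Gaussian version of a tree family is a tree family with the same numbers $\sigma_I$. Taking $r$ large and using (4), we obtain for every $p\geq 2$ and $\epsilon>0$:
$$|D_I|_*\le b\ \text{ a.s. for all }I\quad\Longrightarrow\quad\mathcal W_p(H,H^G)\le C_{p,\epsilon}\,b\,n^\epsilon.\tag{10}$$

**Proposition 9.** *Let $p>2$ and $0\le\alpha<1/p$. Suppose each $D_I$ is a centered function of $(\varepsilon_t)_{t\in I}$, is supported on $I$, and satisfies $[D_I]_p\le|I|^\alpha$. Then*
$$\mathcal W_p(H,H^G)\le Cn^{1/p}.$$

*Proof.* Put $\chi=1/p-\alpha$. Let $m$ be the largest power of two not exceeding $n^{1/(4p)}$, and let
$$b=n^{1/p}m^{-\chi/p},\qquad\text{so that}\qquad m^3\le b\le Cn^{1/p-\chi/(4p^2)}.\tag{11}$$
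Bounded $n$ is trivial, so assume $m\ge4$. Below, $\ell$ ranges over powers of two.

Let $I_k$ be the dyadic intervals of length $m$. Put $\xi_k=(\varepsilon_t)_{t\in I_k}$ and $U_k=U_k(\xi_k)=H^{I_k}$. The triangle inequality gives $[U_k]_p\le Cm$. Call $\xi_k$ *bad* if $|U_k|_*>b$, and *good* otherwise. Let $\pi_k$ be the probability that $\xi_k$ is bad.

*Step 1: bad blocks are rare.* We have $|U_k|_*\le2m^2+\Xi$, where
$$\Xi=\sum_{I\subseteq I_k}|D_I|_*1\{|D_I|_*>m\}.$$
The terms with $|I|=\ell$ are independent. Their $p$-th moments sum to at most $m\ell^{-\chi p}$, and so their means sum to at most $m^{2-p}\ell^{-\chi p}$. Rosenthal's inequality for nonnegative variables, summed over $\ell$, gives $\|\Xi\|_p\le Cm^{1/p}$.

On a bad block $|U_k|_*\le2\Xi$, because $b\ge4m^2$. Hence
$$\mathbb E|U_k|_*^p1\{\xi_k\text{ bad}\}\le Cm,\qquad\pi_k\le Cmb^{-p}=Cm^{1+\chi}/n.\tag{12}$$
Let $J_k(\xi_k)$ be $U_k1\{\xi_k\text{ bad}\}$ minus its mean, and put $J=\sum_kJ_k$. Then $H=F(\xi)+J$, where
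$$F(\xi)=\sum_k(U_k-J_k)+\sum_{|I|>m}D_I.$$

*Step 2: swapping.* Let $\tilde\xi$ be an independent copy of $\xi$. Define
$$(\xi_k',\tilde\xi_k')=\begin{cases}(\tilde\xi_k,\xi_k)&\text{if }\xi_k\text{ or }\tilde\xi_k\text{ is bad},\\(\xi_k,\tilde\xi_k)&\text{otherwise.}\end{cases}$$
The swapping event is symmetric in the two blocks, so $(\xi',\tilde\xi')$ has the law of $(\xi,\tilde\xi)$. In both cases $J_k(\xi_k)=J_k(\tilde\xi_k')$. Therefore **$J$ is independent of $F(\xi')$**. We claim that
$$[F(\xi)-F(\xi')]_p\le Cb.\tag{13}$$

First consider the blocks of length $m$. The differences $R_k=(U_k-J_k)(\xi_k)-(U_k-J_k)(\xi_k')$ are independent and centered, and
$$|R_k|_*\le|U_k(\xi_k)|_*1\{\tilde\xi_k\text{ bad}\}+|U_k(\tilde\xi_k)|_*1\{\xi_k\text{ bad}\}.$$
For $q\in\{2,p\}$ this gives $\sum_k[R_k]_q^q\le Cm^q\sum_k\pi_k\le Cm^{q+\chi}$. By (1), $[\sum_kR_k]_p\le Cm^2\le Cb$.

Next fix $\ell>m$. The differences $R_I=D_I(\xi)-D_I(\xi')$ with $|I|=\ell$ are independent and centered. They satisfy $[R_I]_p\le2\ell^\alpha$, and (12) gives $\mathbb P(R_I\ne0)\le C\ell m^\chi/n$. By Hölder's inequality,
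$$\sum_{|I|=\ell}[R_I]_2^2\le C\,\frac n\ell\,\ell^{2\alpha}\Big(\frac{\ell m^\chi}n\Big)^{1-2/p}\le Cn^{2/p}\ell^{-2\chi}m^\chi.$$
By (1), this level contributes at most $Cn^{1/p}\ell^{-\chi}m^{\chi/2}$. The sum over $\ell>m$ is at most $Cn^{1/p}m^{-\chi/2}\le Cb$. This proves (13).

*Step 3: the good part.* The vector $F$ is the sum of a tree family. Its terms of length less than $m$ vanish, and its terms of length $m$ satisfy $|U_k-J_k|_*\le2b$. For $\ell>m$ we have $\sum_{|I|=\ell}[D_I]_p^p\le n\ell^{-\chi p}\le b^p$.

Truncate each of these higher levels at $b$. By (3), this changes $F$ by at most $Cb\log n$ in $[\,\cdot\,]_p$. Then (10) and (4) give
$$\mathcal W_p(F,F^G)\le C_\epsilon\,b\,n^\epsilon.$$

*Step 4: the bad part.* By (12), $[J_k]_p\le Cm^{1/p}$ and $\pi_k\le C/m$. By (4) and Hölder's inequality,
$$[J_k^G]_p\le C\sqrt{\log2m}\;m^{1/p}\pi_k^{1/2-1/p}\le Cm^{1/p}.$$
Replace each block of $J$ and of $J^G$ by its sum, placed at the last coordinate of the block. This costs at most $C(n/m)^{1/p}m^{1/p}=Cn^{1/p}$. Applying (5) to the block sums gives $\mathcal W_p(J,J^G)\le Cn^{1/p}$.

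*Conclusion.* Put $H'=F(\xi')+J$. Its two terms are independent, so
$$\mathcal W_p(H',(H')^G)\le\mathcal W_p(F,F^G)+\mathcal W_p(J,J^G).$$
By (13) and (4), both $\mathcal W_p(H,H')$ and $\mathcal W_p(H^G,(H')^G)$ are at most $Cb\sqrt{\log2n}$. Altogether
$$\mathcal W_p(H,H^G)\le Cn^{1/p}+C_\epsilon bn^\epsilon.$$
Take $\epsilon=\chi/(4p^2)$ and use (11). $\square$

## 6. Proof of Theorem 1

For an interval $I$, let $X^I$ be the vector with coordinates $\mathbb E(X_t\mid\varepsilon_s,\ s\in I)$ for $t\in I$, and zero elsewhere. For $I=(i,j]$, write $v(I)=v_j-v_i$ and $w(I)=w_j-w_i$. We use the standard facts $X_t=\sum_{k\ge0}P_{t-k}X_t$ and $\|P_{t-k}X_t\|_q\le\delta_q(k)$ [W05]. In particular, $\|X_t\|_q$ and $\|d_t\|_q$ are at most $\Theta_{0,q}$.

**Lemma 10.** *If $q\ge2$ and $0<A<1/2$, then*
$$[X1_I-X^I]_q\le C\mu_{q,A}|I|^{1/2-A},\qquad\Big\|\sum_{t\in I}(X_t-d_t)\Big\|_2\le C\mu_{2,A}|I|^{1/2-A}.\tag{14}$$
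*If $0<A<1$, then*
$$|w(I)-v(I)|\le C\mu_{2,A}^2|I|^{1-A}.\tag{15}$$

*Proof.* Let $I=(i,j]$ and $m=j-i$. Summation by parts gives, for $A<1/2$,
$$\sum_k\sqrt{k\wedge m}\;\delta_q(k)=\sum_{k=1}^m(\sqrt k-\sqrt{k-1})\,\Theta_{k,q}\le C\mu_{q,A}m^{1/2-A}.\tag{16}$$

Put $Q_{t,k}=\mathbb E(X_t\mid\varepsilon_s,s\ge t-k)-\mathbb E(X_t\mid\varepsilon_s,s>t-k)$. Then $\|Q_{t,k}\|_q\le\delta_q(k)$, and $X_t-X_t^I=\sum_{k\ge t-i}Q_{t,k}$ for $t\in I$. For fixed $k$, at most $k\wedge m$ values of $t$ occur, and the $Q_{t,k}$ are martingale differences as $t$ decreases. The inequalities of Burkholder and Doob, with (16), give the first bound in (14).

For fixed $k$, the sum $\sum_{t\in I}(P_{t-k}X_t-P_tX_{t+k})$ reduces to at most $2(k\wedge m)$ orthogonal terms, each of norm at most $\delta_2(k)$. With (16), this gives the second bound.

For (15), put $T=S_j-S_i$. Then
$$w(I)=\sum_{s\le j}\big(\|P_sT\|_2^2+2\,\mathbb E[P_sT\,P_sS_i]\big).$$
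Each projection here has norm at most $\Theta_{0,2}$. Also $\sum_{s\le i}\|P_sT\|_2\le\sum_{k=1}^m\Theta_{k,2}$. For $s\in I$, we have $P_sS_i=0$ and $\|P_sT-d_s\|_2\le\Theta_{j-s+1,2}$. Hence $|w(I)-v(I)|\le5\Theta_{0,2}\sum_{k=1}^m\Theta_{k,2}$, which gives (15). $\square$

Normalize $\mu=1$. Lowering $A$ preserves the bound $\mu_{p,A}\le1$. So, except in the first case of (c), we assume $A<1/2$ and put $\alpha=1/2-A<1/p$. We identify $X$ with $(X_1,\dots,X_n)$. In (a) and (b) we may increase $n$ to the next power of two.

**Part (a).** Put $D_I=X^I$ for a singleton $I$. Otherwise put $D_I=X^I-X^{I'}-X^{I''}$, where $I',I''$ are the halves of $I$. Then $H^I=X^I$, and (14) gives
$$[D_I]_p\le C|I|^\alpha,\qquad[X-H]_p\le Cn^\alpha.$$
Proposition 9 and (4) give $\mathcal W_p(X,X^G)\le Cn^{1/p}$.

**Part (b).** Let $\Gamma$ be white with variances $\mathbb Ed_t^2\le1$. Regard it as the sum of a tree family in which only the singleton terms are nonzero. By (14), $|\sigma_I-\sqrt{v(I)}|\le Cn^\alpha$. Apply Proposition 8, with $r$ large, to this family and to the Gaussian version of $(D_I)$. With (4), it gives
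$$\mathcal W_p(X^G,\Gamma)\le C_\epsilon n^{\alpha+\epsilon}.$$
Taking $\epsilon<1/p-\alpha$ proves (b).

**Part (c).** Suppose first that $A>1-2/p$. We may assume $A<1$. By (15),
$$\Big\|\max_{j\le n}|B(w_j)-B(v_j)|\Big\|_p\le Cn^{(1-A)/2}\sqrt{\log2n}.$$
Since $(1-A)/2<1/p$, the claim follows from (b).

Now assume (ND) instead. By (14) and (15), there is $l_1$ such that every interval $I\subseteq[1,n]$ with $|I|\ge l_1$ satisfies $v(I)\ge c|I|/2$ and $w(I)\ge0$. On shorter intervals, $v(I)$ and $|w(I)|$ are bounded.

Consequently $\hat w_j=\max_{0\le i\le j}w_i$ satisfies $0\le\hat w_j-w_j\le C$. Using (15) again,
$$\big|\sqrt{\hat w(I)}-\sqrt{v(I)}\big|\le C|I|^{1/2-A}\qquad\text{for all intervals }I\subseteq[1,n].$$
Let $\hat\Gamma$ be white with the bounded variances $\hat w_t-\hat w_{t-1}$. Pad $\Gamma$ and $\hat\Gamma$ with zeros to a dyadic length. Proposition 8 gives $\mathcal W_p(\Gamma,\hat\Gamma)\le C_\epsilon n^{\alpha+\epsilon}$. Finally,
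$$\Big\|\max_{j\le n}|B(\hat w_j)-B(w_j)|\Big\|_p\le C\sqrt{\log2n}.$$
This proves (c).

**The error is $o(n^{1/p})$ under (UI).** We have just shown that the Gaussian vectors in (a), (b) and (c) are within $o(n^{1/p})$ of each other. So it suffices to treat (b).

Choose $q>p$ close to $p$, and then $A'$, such that
$$\tfrac12-\tfrac1q<A'<(A+1)\tfrac pq-1 .$$
Note that $A'<1/2$. Hölder's inequality on dyadic ranges of $k$ gives
$$\sum_k(k+1)^{A'}\delta_p(k)^{p/q}\le C.\tag{17}$$

Let $\mathrm{cl}_b$ denote clipping to $[-b,b]$. Put
$$\bar X_t=\mathrm{cl}_b(X_t)-\mathbb E\,\mathrm{cl}_b(X_t),\qquad R=X-\bar X,\qquad \pi=\sup_t\mathbb P(|X_t|>b).$$
We have $|\mathrm{cl}_b(x)-\mathrm{cl}_b(y)|\le\min(2b,|x-y|)$. The function $x-\mathrm{cl}_b(x)$ is $1$-Lipschitz and vanishes on $[-b,b]$. By (17) and Hölder's inequality,
$$\mu_{q,A'}(\bar X)\le Cb^{1-p/q},\qquad\mu_{p,A}(R)\le1,\qquad\mu_{2,A}(R)\le(2\pi)^{1/2-1/p}.\tag{18}$$

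Fix $a>0$ and take $b=(an)^{1/p}$. By (UI), $\pi=o(1/n)$ and $\varrho:=\sup_t\|R_t\|_p\to0$. Let $\bar\Gamma$ be the white vector associated with $\bar X$. Part (b), applied in $L^q$, gives
$$\mathcal W_q(\bar X,\bar\Gamma)\le Cb^{1-p/q}n^{1/q}=Ca^{1/p-1/q}n^{1/p}.$$
Since $\|d_t-\bar d_t\|_2\le\mu_{2,A}(R)$, (2) and (18) give $\mathcal W_p(\Gamma,\bar\Gamma)\le C\sqrt n\,\mu_{2,A}(R)=o(n^{1/p})$.

It remains to bound $R$. Form its tree family as in part (a). For $|I|=\ell$, we have $[D_I]_p\le C\min(\ell^\alpha,\ell\varrho)$ and $[D_I]_2\le C\mu_{2,A}(R)\ell^\alpha$. Applying (1) at each dyadic level gives
$$[R]_p\le Cn^\alpha+Cn^{1/p}\sum_{\ell=1,2,4,\dots}\min(\ell^{\alpha-1/p},\ell\varrho)+C\sqrt n\,\mu_{2,A}(R).$$
This is $o(n^{1/p})$ by dominated convergence. Thus $\limsup_n n^{-1/p}\mathcal W_p(X,\Gamma)\le Ca^{1/p-1/q}$. Let $a\to0$. $\square$

## 7. Proof of Theorem 2

Keep the normalizations of Section 6. Let $I_j=(2^j,2^{j+1}]$ and $b_j=2^{j/p}$ for $j\ge0$.

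**General series.** The vectors $X^{I_j}$ are independent. By (14) and Theorem 1(b) for the shifted series,
$$\mathcal W_p(X^{I_j},\Gamma1_{I_j})\le Cb_j.$$
Realize these couplings using independent auxiliary uniform variables, and add an independent $\Gamma_1$. The resulting $\Gamma_t$ are independent, so they can be written as $B(v_t)-B(v_{t-1})$.

By (14), $[(X-\Gamma)1_{I_j}]_p\le Cb_j$. Markov's inequality and the Borel–Cantelli lemma give $|(X-\Gamma)1_{I_j}|_*=o(b_jj^{1/p+\epsilon})$ almost surely. Summing over $j$ proves the first assertion.

If the original exponent exceeds $1-2/p$, use (15) with some $A\in(1-2/p,1)$. Gaussian tail bounds give $B(w_n)-B(v_n)=O(n^{(1-A)/2}\sqrt{\log n})$ almost surely. This proves the second assertion.

**Stationary series.** Let $\bar X^{(j)}$ be the centered series clipped at $b_j$, and let $\sigma_j^2$ be its long-run variance. Put $\mu_j=\mu_{q,A'}(\bar X^{(j)})$, with $q,A'$ as in (17). For $x\ge0$,
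$$\sum_j2^{j(1-q/p)}\min(2b_j,x)^q\le Cx^p.$$
Apply this with $x=|X_1-X_{1,\{1-k\}}|$ and take expectations. Since $\mu_{q,A'}\le\sum_k(k+1)^{A'}\delta_q(k)$, Minkowski's inequality and (17) give
$$\Big(\sum_j2^{j(1-q/p)}\mu_j^q\Big)^{1/q}\le C\sum_k(k+1)^{A'}\delta_p(k)^{p/q}<\infty.$$

Repeat the construction above in $L^q$, using $\bar X^{(j)}$ on $I_j$. It produces i.i.d. standard normals $N_t$ with
$$[(\bar X^{(j)}-\sigma_jN)1_{I_j}]_q\le C\mu_j2^{j/q}.$$
After division by $b_j$, the $q$-th powers of these bounds are summable. Hence $|(\bar X^{(j)}-\sigma_jN)1_{I_j}|_*=o(b_j)$ almost surely.

Next let $\pi_j=\mathbb P(|X_1|>b_j)$. Since $\sum_j2^j\pi_j<\infty$, almost surely no clipping occurs on $I_j$ for large $j$. The centering contributes at most
$$2^j|\mathbb E\,\mathrm{cl}_{b_j}(X_1)|\le b_j\,\mathbb E|X_1|^p1\{|X_1|>b_j\}=o(b_j).$$

Finally, (18) gives $|\sigma-\sigma_j|\le C\pi_j^{1/2-1/p}$. With $r=2p/(p-2)$,
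$$b_j^{-r}\,[(\sigma-\sigma_j)N1_{I_j}]_r^r\le C2^j\pi_j,$$
which is summable. Altogether $|(X-\sigma N)1_{I_j}|_*=o(b_j)$ almost surely. Sum over $j$ and embed $(N_t)$ in a Brownian motion. $\square$

## 8. Proof of Theorem 3

In (i) and (ii), the innovations are standard normal and $X_1=0$.

**(i)** Let $0<A<1/2$. For $m=1,2,4,\dots$, put $Z_m=m^{-1/2}\sum_{s=1}^m\varepsilon_s$ and
$$X_t=m^{-1/2-A}\sin Z_m\qquad(m<t\le2m).$$
This series is bounded. Replacing one innovation changes $X_t$ by at most $Cm^{-1-A}$ in $L^p$, and only lags $k<2m$ matter. Hence $\delta_p(k)\le C(k+1)^{-1-A}$ and $\mu_{p,A}<\infty$.

We have $m^{A-1/2}(S_{2m}-S_m)=\sin Z_m$, which has a fixed non-Gaussian law. An error $o_P(n^{1/2-A})$ would make this law a weak limit of Gaussian laws, which is impossible. Take $A=\frac12-\frac1p$.

**(ii)** Let $A=1-2/p$. For $m=1,4,16,\dots$, put
$$X_t=\varepsilon_t\quad(m<t\le2m),\qquad X_t=m^{-1-A}\sum_{s=m+1}^{2m}\varepsilon_s\quad(2m<t\le4m).$$
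The series is Gaussian with bounded variances, so (UI) holds. Again $\delta_p(k)\le C(k+1)^{-1-A}$. We have
$$S_{4m}-S_{2m}=O_P(m^{1/2-A})=o_P(m^{1/p}),$$
whereas
$$w_{4m}-w_{2m}=m\big((1+2m^{-A})^2-1\big)\ge4m^{2/p}.$$
So $B(w_{4m})-B(w_{2m})$ is not $o_P(m^{1/p})$, and the approximation fails.

**(iii)** We use rare large values of long moving averages. A related device appears in Jirak's work on Berry–Esseen bounds [J].

Choose $A'>A$ and $\eta>0$ with $A'+2\eta<\frac12-\frac1p$. Let each innovation consist of independent standard normals $\varepsilon_t^{(m)}$, indexed by $m=1,2,4,\dots$. For $m\ge2$, put
$$M=\lceil m^p\rceil,\qquad\lambda=\frac{\sqrt{2\log M}}p,\qquad Z_t^{(m)}=m^{-1/2}\sum_{k=0}^{m-1}\varepsilon_{t-k}^{(m)}.$$
Define
$$U_t^{(m)}=m^{-1/2-A'}M^{-1/p}\big(e^{\lambda Z_t^{(m)}}-e^{\lambda^2/2}\big),\qquad X_t=\varepsilon_t^{(1)}+\sum_{m\ge2}U_t^{(m)}.$$
Since $\|e^{\lambda Z_t^{(m)}}\|_p=M^{1/p}$, the sum converges in $L^p$. The series is stationary and so satisfies (UI). The independent term $\varepsilon_t^{(1)}$ gives (ND).

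Replacing one innovation changes $U_t^{(m)}$ by at most $C\lambda m^{-1-A'}$ in $L^p$, and only lags $k<m$ matter. Summing over dyadic $m>k$ gives $\delta_p(k)\le C(k+1)^{-1-A}$.

Take $n=2mM$, so that $n^{1/p}\asymp m^{1+1/p}$. Consider the windows
$$E_i=(2im-\lfloor\eta m\rfloor,\,2im],\qquad 1\le i\le M.$$
The averages of $Z^{(m)}$ over these windows are i.i.d. centered normals of variance at least $1-\eta$. With probability tending to one, the largest exceeds $(1-\eta)\sqrt{2\log M}$. By Jensen's inequality, the sum of $U_t^{(m)}$ over the corresponding window is then at least
$$c\,m^{1/2-A'}M^{(1-2\eta)/p}\ge c\,m^{3/2-A'-2\eta}.$$
The other components are independent of the choice of window, and they contribute $O_P(m)$ on it. Since $\frac32-A'-2\eta>1+\frac1p$, there is $\epsilon>0$ such that
$$\mathbb P\Big(\max_i\sum_{t\in E_i}X_t>n^{1/p+\epsilon}\Big)\to1.\tag{19}$$

Suppose a Gaussian approximation had error $o_P(n^{1/p})$. Each window sum of $X$ has $L^2$ norm $O(m)=o(n^{1/p})$. So the Gaussian increments over the windows would have standard deviations $o(n^{1/p})$, uniformly in $i$. Their maximum would be $o_P(n^{1/p}\sqrt{\log n})$, and the same would hold for the window sums of $X$. This contradicts (19). $\square$
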